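# A limit law for the entanglement spectrum of the quantum Fermi–Pasta–Ulam chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conformal field theory predicts a universal distribution, the Calabrese–Lefevre law, for the Schmidt coefficients of a critical quantum chain. The exact methods available for free models do not apply to interacting, non-integrable ones. In this work we prove the prediction, in the spectral window that carries asymptotically all of the weight, for a class of massless anharmonic chains. The class contains every uniformly convex quartic Fermi–Pasta–Ulam chain, with no smallness condition on the coupling. For a macroscopic arc of a ring of $N$ oscillators, we show that the entanglement energy is asymptotically normal, with mean and variance parameters both equal to $\frac13\log N$. We also determine, to second order, the Schmidt rank needed to approximate the ground state to a given accuracy.

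*Keywords*: entanglement spectrum, Fermi–Pasta–Ulam chain, log-concave measure, homogenization.

## 1. Introduction

The ground state of a critical quantum chain is expected to be entangled in a way that depends only on its central charge $c$ [1, 2]. For an arc $A$ occupying a fixed fraction of a ring of $N$ sites, conformal field theory gives $\operatorname{tr}\rho_A^n\approx e^{-b(n-1/n)}$ with $b=\frac c6\log N$. Calabrese and Lefevre [3] inverted this formula to predict the whole spectrum of $\rho_A$. Their law has a simple probabilistic form. Pick an eigenvalue with probability equal to itself, and let $Z$ be minus its logarithm. Then $Z-b$ should be a sum of a Poisson($b$) number of standard exponential variables. In particular, $Z$ should be asymptotically normal with mean and variance $\frac c3\log N$. This window governs the error of a Schmidt truncation, and the law is used in finite-entanglement scaling [4] and in one-shot information theory for conformal fields [5].

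Analytic results for critical chains rely mostly on the quasi-free structure of spin chains such as the XX model [6] and of harmonic lattices; see [7, 8]. For interacting chains, area laws are known in the presence of a gap [9], also for bosons [10], and upper bounds on the entropy can be derived from thermodynamic information [11]. We know of no published proof of the limit law for an interacting, non-integrable chain. The entropy alone cannot give it, being only the mean of $Z$. Neither can the replica moments $n=2,3,\dots$, which are dominated by eigenvalues of vanishing total weight. Moreover, the nonlinearity becomes negligible only at long wavelengths, whereas the cut between $A$ and its complement is microscopic.

In this work we prove the limit law, with $c=1$, for chains with a uniformly convex nearest-neighbour potential of at most quartic growth. We split the oscillators of $A$ into coarse and fine modes, and treat the two groups by different methods.

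For the coarse modes we show that long-wavelength phonons are nearly in their vacuum, with a renormalized speed of sound. We use the Helffer–Sjöstrand representation [12], as Naddaf and Spencer did for gradient fields [13], but with the Langevin dynamics preconditioned by the Gaussian reference measure [14]. Our expansion of the averaged response follows [15, 16], and controlling it by a Poincaré inequality is a standard idea in quantitative homogenization [17]. The fine modes are not close to Gaussian. We show instead that they are weakly entangled, using the Brascamp–Lieb inequality [18] and Milman's spectral comparison [19], which is based on Caffarelli's contraction theorem [20]. The two estimates are combined by arguments of information spectrum type [21].

The paper thus makes two contributions: the limit law itself, and a quantitative estimate of the phonon occupation numbers that allows an unbounded $V''$. Section 2 states the main results and treats the harmonic chain. Section 3 proves the occupation estimate. Section 4 introduces the splitting and completes the proof. Examples are given in section 5, and section 6 lists what remains open.

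## 2. The chain and its entanglement spectrum

### 2.1. Problem setup

We consider the Hamiltonian
$$H=\frac12\sum_{x\in\mathbb Z_N}p_x^2+\sum_{x\in\mathbb Z_N}V(q_{x+1}-q_x),\qquad p_x=-i\partial_{q_x}.$$

**Assumptions A.1.** The potential $V$ is smooth, and

(i) $V''(r)\ge1$ and $|V'''(r)|\le C(1+|r|)$ for all $r$;

(ii) either $V''$ is bounded, or $V''(r)\ge cr^2$ for some $c>0$.

Any positive lower bound on $V''$ can be normalized to $1$ by rescaling $q$. The affine part of $V$ adds only a constant to $H$. We may therefore assume that $V_1(r)=V(r)-r^2/2$ is convex with $V_1(0)=V_1'(0)=0$.

The centre of mass $\bar q=N^{-1}\sum q_x$ separates and moves freely. The remaining Hamiltonian $H_{\rm int}$ acts on $X=\{\sum q_x=0\}$, has discrete spectrum, and has a unique positive ground state $\psi_{\rm int}$. Some regularization of the zero mode is necessary [22]. We put it in a fixed wave packet and study the normalized state
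$$\psi(q)\propto\psi_{\rm int}(q-\bar q\mathbf 1)\,e^{-\bar q^2/2}.$$
No mass term is added to the chain.

Fix $\alpha\in(0,\frac12]$. Let $A=\{1,\dots,\ell\}$ with $\alpha N\le\ell\le(1-\alpha)N$, and let $B$ be its complement. Let $\varrho_1\ge\varrho_2\ge\cdots$ be the eigenvalues of the reduced state $\rho_A$ of $\psi$. The *entanglement energy* is $Z=-\log\varrho_j$, where $j$ is chosen with probability $\varrho_j$. We write $L=\log N$, and $\Phi$ for the standard normal distribution function.

**Theorem 2.1.** *Let $V$ satisfy Assumptions A.1. There is $C=C(V,\alpha)$ such that*
$$\sup_{t\in\mathbb R}\left|\mathbb P\left(Z\le \frac L3+t\sqrt{\frac L3}\right)-\Phi(t)\right|\le CL^{-1/8}.$$

**Corollary 2.2.** *For $0<\epsilon<1$, let $\chi(\epsilon)$ be the least Schmidt rank of a vector $\varphi$ with $\|\psi-\varphi\|^2\le\epsilon$. Then*
$$\log\chi(\epsilon)=\frac L3+\sqrt{\frac L3}\,\Phi^{-1}(1-\epsilon)+O_\epsilon(L^{3/8}).$$

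*Proof.* The best error at rank $\chi$ is $\sum_{j>\chi}\varrho_j$. At most $e^a$ eigenvalues are $\ge e^{-a}$, and $\sum_{j\le\chi}\varrho_j\le\mathbb P(Z\le\log\chi+t)+e^{-t}$. Take $t=L^{1/4}$ and apply Theorem 2.1. ∎

In what follows $N$ is large, and the constants $c,C>0$ depend only on $V$ and $\alpha$. We write $(\nabla g)_x=g_{x+1}-g_x$, $q(f)=\sum f_xq_x$ and $p(g)=\sum g_xp_x$. Fourier transforms are unitary, and $|x-y|$ is the distance on the ring. A subscript $A$ on a matrix denotes its principal block.

Let $\Omega^\circ$ be the Fourier multiplier $\omega_k=2|\sin(k/2)|$, and put
$$\Omega=\Omega^\circ+N^{-2}\mathbf 1\mathbf 1^T,\qquad Q=\Omega^{-1}.$$
Summing the Fourier series gives
$$\langle g,\Omega g\rangle=\frac12\sum_{x\ne y}\kappa_{xy}(g_x-g_y)^2+\bar g^2,\qquad \kappa_{xy}=\frac{\sin(\pi/N)}{N\sin\frac{\pi(|x-y|+1/2)}N\sin\frac{\pi(|x-y|-1/2)}N}\asymp\frac1{|x-y|^2}.\tag{1}$$

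### 2.2. Properties of the ground state

Write $\psi=e^{-W}$ and $M=\operatorname{Hess}W$, and let $\mathbb E$ denote expectation under $\psi^2$. We use two results of [18]. Marginals of log-concave functions are log-concave (Prékopa's theorem). For a probability density $e^{-S}$ with $\operatorname{Hess}S>0$, we have $\operatorname{Var}F\le\mathbb E\langle\operatorname{grad}F,(\operatorname{Hess}S)^{-1}\operatorname{grad}F\rangle$ (the Brascamp–Lieb inequality).

**Lemma 2.3.**

(i) $M\ge\Omega$.

(ii) *The matrix $M^\circ=M-N^{-2}\mathbf 1\mathbf 1^T$ annihilates constants and has non-positive off-diagonal entries.*

(iii) $\mathbb E\|M^\circ g\|^2=\mathbb E[V''(q_1-q_0)]\,\|\nabla g\|^2\le C\|\nabla g\|^2$.

*Proof.* Let $\psi_h=e^{-\langle q,\Omega^\circ q\rangle/2}$. Up to normalization, $\psi_{\rm int}=\lim_{t\to\infty}e^{-tH_{\rm int}}\psi_h$.

For (i), apply the Trotter formula to the harmonic Hamiltonian and $\sum V_1((\nabla q)_x)$. Both factors preserve the class of log-concave functions times $\psi_h$, the first by Mehler's formula and Prékopa's theorem. This is the argument of [18, Theorem 6.1].

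For (ii), regard functions on $X$ as functions on $\mathbb R^N$ that are constant along $\mathbf 1$. Apply the Trotter formula to the kinetic and potential energies. The function $\psi_h$, the heat kernel and the factors $e^{-tV(q_{x+1}-q_x)}$ are log-supermodular. This property is preserved by products, marginals and limits [23].

For (iii), we may assume $\bar g=0$. Let $\mathcal V$ be the total potential and $E_0$ the ground state energy. Differentiating the eigenvalue equation gives $(H_{\rm int}-E_0)\partial_g\psi=-(\partial_g\mathcal V)\psi$. Hence
$$\langle\partial_g\psi,(H_{\rm int}-E_0)\partial_g\psi\rangle=\tfrac12\mathbb E\,\partial_g^2\mathcal V.\tag{2}$$
By the ground state representation, the left side equals $\frac12\mathbb E\|Mg\|^2$. The Gaussian decay given by (i) justifies the integrations by parts. Finally, $q_1-q_0$ has mean zero by translation invariance and bounded variance by (i). So $\mathbb EV''\le C$. ∎

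### 2.3. The harmonic chain

For $v\in[1,C]$, let $\psi^0\propto e^{-v\langle q,\Omega q\rangle/2}$. It is annihilated by the operators
$$a(f)=v\,q(f)+i\,p(Qf),\qquad [a(f),a(f')^*]=2v\langle f,Qf'\rangle .$$

A *subsystem* is a pair of subspaces $F,G\subset\mathbb R^N$ whose Euclidean pairing is non-degenerate. The operators $q(f)$ and $p(g)$, with $f\in F$ and $g\in G$, generate a tensor factor of the Hilbert space. We can choose dual bases such that
$$\langle f_i,g_j\rangle=\langle f_i,Qf_j\rangle=\delta_{ij},\qquad\langle g_i,\Omega g_j\rangle=e^{u_i}\delta_{ij},\qquad u_1\ge u_2\ge\dots\ge0.\tag{3}$$
The reduced state of $\psi^0$ is then a product of one-mode thermal states [7, 24]. A mode with parameter $u$ has eigenvalues $(1-e^{-\vartheta})e^{-j\vartheta}$, $j\ge0$, where $e^u=\coth^2(\vartheta/2)$. Its entanglement energy has mean and variance
$$s(u)=\frac{\vartheta}{e^\vartheta-1}-\log(1-e^{-\vartheta}),\qquad d(u)=\frac{\vartheta^2}{4\sinh^2(\vartheta/2)}.$$
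Direct computation gives
$$s'\ge\tfrac12,\qquad |s'|+|d'|\le C\log^2(2+1/u),\tag{4}$$
and the third absolute central moment is at most $Cu\log^3(2+1/u)$. As functions of $\vartheta\in(0,\infty)$, the quantities $u$, $s$ and $d$ are decreasing, with integrals $\pi^2/2$, $\pi^2/3$ and $\pi^2/3$.

From now on, $u_i$ denotes the parameters of the subsystem $A$. The numbers $e^{u_i}$ are the eigenvalues of $Q_A\Omega_A$, and we put $u_i=0$ for $i>\ell$. Let $L'=L-10\log L$, and define
$$u_i^*=\log\coth^2\frac{\pi^2(i+2)}{2L'}\quad(1\le i\le L\log L),\qquad u_i^*=0\quad(i>L\log L).$$
Comparing sums with integrals gives
$$\sum u_i^*=\frac L2+O(\log L),\qquad\sum s(u_i^*)=\frac L3+O(\log L),\qquad\sum d(u_i^*)=\frac L3+O(\log L).\tag{5}$$

**Lemma 2.4.** *We have $u_i\ge u_i^*$ for all $i$, and $\sum_i(u_i-u_i^*)\le C\log L$. In particular, $u_1\le C\log L$.*

*Proof.* By (5), it suffices to prove that $\sum u_i\le L/2+C$ and that $u_i\ge u_i^*$.

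*The sum.* Let $T_n$ be the $n\times n$ Toeplitz matrix with symbol $2|\sin(k/2)|$, whose entries are $4/(\pi(1-4(x-y)^2))$. The Fisher–Hartwig asymptotics [25] give $\det T_n\le Cn^{1/4}$.

For $n<N$, let $\Omega^\circ_n$ be the block of $\Omega^\circ$ on $n$ consecutive sites. It is obtained from $T_n$ by periodizing the entries, so $T_n-\Omega_n^\circ$ is entrywise non-negative. So is $T_n^{-1}$, because $T_n$ is positive definite with non-positive off-diagonal entries. Concavity of $\log\det$ now gives $\det\Omega_n^\circ\le\det T_n$.

By (1) we have $\Omega^\circ_\ell\ge c/N$, and hence $\det\Omega_A\le C\det\Omega^\circ_\ell$. To bound $\det Q_A$, use the basis formed by $f=1_A/\ell$ and the vectors $\delta_{x+1}-\delta_x$, $1\le x<\ell$. This change of basis has determinant $\pm1$. The Gram matrix of the differences with respect to $Q$ is $\Omega^\circ_{\ell-1}$, and $\langle f,Qf\rangle\le C$ by the Fourier series of $f$. Fischer's inequality gives $\det Q_A\le C\det\Omega_{\ell-1}^\circ$. Therefore $\sum u_i=\log\det(Q_A\Omega_A)\le L/2+C$.

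*The lower bound.* By the Schur complement formula, the squared singular values of $\Omega_A^{-1/2}\Omega_{AB}\Omega_B^{-1/2}$ are $1-e^{-u_i}$. Thus, for $0<\sigma<1$, we have $e^{u_i}>(1-\sigma^2)^{-1}$ whenever the form
$$\mathcal Z(g)=\sigma\langle g,\Omega g\rangle+2(1-\sigma)\langle1_Ag,\Omega1_Bg\rangle$$
is negative on a subspace of dimension $i$.

On the circle $\mathbb R/N\mathbb Z$, let $|\cdot|_{\rm ch}$ denote chord length. The Dirichlet energy of the harmonic extension of a function $\mathsf g$ to the disc is
$$\mathcal E(\mathsf g)=\sum_k|k||\hat{\mathsf g}_k|^2=\frac1{2\pi}\iint\frac{(\mathsf g(x)-\mathsf g(y))^2}{|x-y|_{\rm ch}^2}\,dx\,dy.$$
For $\phi\in H_0^1(-L',L')$, extended by zero, put
$$\mathsf g(x)=\phi\big(\log|x-\tfrac12|_{\rm ch}-\log|x-\ell-\tfrac12|_{\rm ch}\big).$$
Let $\mathsf g_A,\mathsf g_B$ be its restrictions to the two arcs between $\frac12$ and $\ell+\frac12$. Map the disc conformally onto a strip of width $\pi$, sending these two points to infinity. Both boundary values become $\phi$, so
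$$\mathcal E(\mathsf g)=2\int t\tanh\frac{\pi t}2\,|\hat\phi|^2dt,\qquad\mathcal E(\mathsf g_A,\mathsf g_B)=-\int\frac t{\sinh\pi t}\,|\hat\phi|^2dt.$$

Assume $\int\mathsf g=0$, and let $g_x=\int_{x-1/2}^{x+1/2}\mathsf g$. For $k\neq0$ we have $\hat g_k=\sum_{k'\in k+2\pi\mathbb Z}\hat{\mathsf g}_{k'}\,2\sin(k'/2)/k'$. Since $\sum_{k'}(\omega_k/k')^2=1$, the Cauchy–Schwarz inequality gives $\langle g,\Omega g\rangle\le\mathcal E(\mathsf g)$.

The supports of $\mathsf g_A$ and $\mathsf g_B$ are at distance at least $cL^{10}$. Between them, $\kappa$ agrees with $1/(\pi|x-y|^2_{\rm ch})$ up to a factor $1+O(L^{-10})$. The rank-one part of $\Omega$ makes a non-positive contribution to the cross term, because $\bar g=0$. Consequently
$$\mathcal Z(g)\le2\int h(t)|\hat\phi|^2dt+CL^{-10}\|\phi\|^2,\qquad h(t)=\sigma t\coth\pi t-\frac t{\sinh\pi t}.$$
The partial fraction expansion of $\coth$ and the product formula for $\sinh$ show that $h$ is an increasing concave function of $t^2$.

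Put $t_j=\pi j/(2L')$ and $\sigma=1/\cosh\pi t_{i+2}$. Let $\phi$ range over the span of the first $i+1$ Dirichlet sine functions, subject to $\int\mathsf g=0$. Then $\|\phi'\|\le t_{i+1}\|\phi\|$, so Jensen's inequality bounds the integral by $h(t_{i+1})\|\phi\|^2$. For $i\le L\log L$,
$$h(t_{i+1})\le-cL^{-2}e^{-\pi t_{i+1}}\le-cL^{-7}.$$
Thus $\mathcal Z$ is negative on a space of dimension at least $i$, and $e^{u_i}>\coth^2\pi t_{i+2}=e^{u_i^*}$. ∎

## 3. Long-wavelength phonons

This section proves the following estimate. It is a quantitative form of Feynman's single-mode picture [26].

**Proposition 3.1.** *For all $f,g\in\mathbb R^N$,*
$$\|q(f)\psi\|^2\le C\langle f,Qf\rangle,\qquad\|p(g)\psi\|^2\le C\langle g,\Omega g\rangle.\tag{6}$$
*Moreover, there is $v=v_N\in[1,C]$ such that, whenever $\bar f=0$,*
$$\|a(f)\psi\|^2\le\sum_{0<|k|\le\pi}\varepsilon(|k|)\frac{|\hat f_k|^2}{\omega_k},\qquad\varepsilon(\delta)=C\exp\big(-c\log^{1/6}(\pi/\delta)\big).\tag{7}$$

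### 3.1. A finite-dimensional model

For $\beta\ge1$, let $\mathbb G=\mathbb Z_N\times\mathbb R/\beta\mathbb Z$, with points $z=(x,t)$ and frequencies $\xi=(k,\nu)$. Let $\mathcal X$ be the space of real fields on $\mathbb G$ whose frequencies satisfy $k\ne0$ and $|\nu|\le\nu_{\max}$. We give it the Hilbert norm $\|\phi\|_0^2=\int_{\mathbb G}(\partial_t\phi)^2+(\nabla\phi)^2$ and the probability measure
$$\mu(d\phi)\propto e^{-\mathcal S(\phi)}d\phi,\qquad\mathcal S(\phi)=\tfrac12\|\phi\|_0^2+\int_{\mathbb G}V_1(\nabla\phi).$$
This measure is translation invariant. Let $r=\nabla\phi(0,0)$, which has mean zero.

**Lemma 3.2.** *Uniformly in $N,\beta,\nu_{\max}$, we have $\mu(|r|>s)\le Ce^{-cs^2}$. If $V''(r)\ge cr^2$, then $\mu(|r|>s)\le Ce^{-cs^{8/3}}$.*

*Proof.* For $\Lambda\ge1$ we have $\int_0^1(\dot h^2+\Lambda h^2)\ge c\sqrt\Lambda\,h(0)^2$. With $\Lambda=1$, this shows that the Hessian of $\mathcal S$ dominates $c\,r^2$ as a quadratic form. The Brascamp–Lieb inequality then bounds the variance of $r$ under every exponential tilt. This proves the first claim.

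For the second, let $P(r)=c_0\Lambda^2e^{-r^2/\Lambda}$, with $c_0$ so small that $V''-P''\ge c\Lambda$ for all $\Lambda\geq1$. Let $\mu'$ be obtained by replacing $V$ with $V-P$ on the bond $x=0$ for $0\le t\le1$. Then $d\mu/d\mu'\le e^{c_0\Lambda^2}$. Under $\mu'$, the variable $r$ is sub-Gaussian about its mean $m'$, with variance proxy $C\Lambda^{-1/2}$. Hence $\mu(|r-m'|>C\Lambda^{3/4})\le2e^{-\Lambda^2}$. Together with the first claim, this forces $|m'|\le C\Lambda^{3/4}$ for large $\Lambda$, and the result follows. ∎

### 3.2. The effective stiffness

Let $G(\xi)=\mathbb E_\mu|\hat\phi(\xi)|^2$. Define the stiffness $\Theta$ and the symbol $\varpi$ by
$$G(\xi)=\frac1{\nu^2+\Theta(\xi)\,\omega_k^2},\qquad\varpi(\xi)=\frac{\omega_k^2}{\nu^2+\omega_k^2}.$$
The Brascamp–Lieb and Cramér–Rao inequalities give $1\le\Theta\le\mathbb E_\mu V''(r)\le C$.

**Lemma 3.3.** *Let $\delta$ be small and $\beta,\nu_{\max}\ge1/\delta$. If $\xi,\xi'$ are frequencies of $\mathcal X$ with $|\xi|,|\xi'|\le\delta^2$, then*
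$$|\Theta(\xi)-\Theta(\xi')|\le\frac{C\exp(-c\log^{1/6}(1/\delta))}{\min(\varpi(\xi),\varpi(\xi'))}.$$

*Proof.* Put $D=\log(1/\delta)$ and $T=D^{1/6}$. Since $k\neq0$, we have $N\ge1/\delta$.

*Step 1: representation.* Let $(\phi_s)_{s\in\mathbb R}$ be the stationary solution of $d\phi_s=-\operatorname{grad}\mathcal S(\phi_s)\,ds+\sqrt2\,d\mathsf B_s$ in the Hilbert space $\mathcal X$. In this proof, expectations and the norms $\|\cdot\|_p$ refer to its law. This law is invariant under the translations $\tau_z$, $z\in\mathbb G$.

Let $R=\nabla:\mathcal X\to L^2(\mathbb G)$, so that $\|R\|\le1$. The derivative of the flow satisfies
$$\dot U_s=-(1+R^*V_1''(\nabla\phi_s)R)\,U_s,\qquad U_0=1,\qquad\|U_s\|\le e^{-s}.$$
By the Helffer–Sjöstrand formula [12], the covariance operator of $\mu$ on $\mathcal X$ is $\int_0^\infty\mathbb EU_s\,ds$.

The operator $\Pi=RR^*$ has symbol $\varpi$ on the frequencies of $\mathcal X$, and symbol zero elsewhere. It is bounded on $L^4(\mathbb G)$ by an absolute constant. Indeed, it is a second-order Riesz transform on the product of a discrete abelian group and a circle, for which this bound is proved in [27], followed by a Dirichlet projection in $t$.

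Decompose a random variable as $F=\sum_\theta F^\theta$, where $F^\theta\circ\tau_z=e^{i\theta\cdot z}F^\theta$. Let $\Pi_\xi$ multiply $F^\theta$ by the symbol of $\Pi$ at $\xi+\theta$. By stationarity, $\Pi_\xi$ is bounded on $L^4$ of the probability space by the same constant.

Let $e$ be the plane wave with $Re=e^{i\xi\cdot z}$, so that $\|e\|_0^2=N\beta/\varpi(\xi)$. Then $(RU_se)(z)=e^{-s}e^{i\xi\cdot z}\,y_s\circ\tau_z$, where
$$\dot y_s=-\Pi_\xi(b_sy_s),\qquad y_0=1,\qquad b_s=V_1''(\nabla\phi_s(0,0))\ge0.$$
It follows that $|\mathbb Ey_s|\le1$, that $\|y_s\|_2^2\le1/\varpi(\xi)$, and that
$$Y:=\frac1{1+\varpi(\xi)(\Theta(\xi)-1)}=\int_0^\infty e^{-s}\,\mathbb Ey_s\,ds.\tag{8}$$

*Step 2: truncation.* Keep the process $\phi_s$, but clip the argument of $V_1''$ to $[-T^2,T^2]$. Denote the resulting objects by $\tilde b,\tilde U,\tilde y$, and let $\tilde Y=\int_0^\infty e^{-s}\mathbb E\tilde y_s\,ds$. They obey the same bounds. Let $b_{\max}=\sup\tilde b$. By Gronwall's inequality, $\|\tilde y_s\|_4\le e^{Cb_{\max}s}$. Duhamel's formula for $U_s-\tilde U_s$, with $\|U\|$ bounded as above, gives
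$$|\mathbb Ey_s-\mathbb E\tilde y_s|\le\int_0^s\|(b_\sigma-\tilde b_\sigma)\tilde y_\sigma\|_2\,d\sigma\le s\,\|b_0-\tilde b_0\|_4\,e^{Cb_{\max}s}.$$
By Lemma 3.2, one of two cases holds:

- $b_{\max}\le C$ and $\|b_0-\tilde b_0\|_4\le Ce^{-cT^4}$;
- $b_{\max}\le CT^4$ and $\|b_0-\tilde b_0\|_4\le Ce^{-cT^{16/3}}$.

In either case the right side above is at most $Ce^{-T}$ for $s\le T$. Therefore $|Y-\tilde Y|\le Ce^{-T}$.

*Step 3: resummation.* Write $\Pi_\xi=\varpi(\xi)\mathbb E+P_\xi$. Then $0\le P_\xi\le1$ on $L^2$, and $P_\xi$ annihilates constants. Let $w_s$ solve $\dot w_s=-P_\xi(\tilde b_sw_s)$ with $w_0=1$, and put $\gamma_\xi(s)=\mathbb E[\tilde b_sw_s]$.

Write $w=1+P_\xi^{1/2}h$, with $h_0=0$ and $\dot h=-P_\xi^{1/2}(\tilde bw)$. Then
$$\tfrac12\tfrac d{ds}\|h\|_2^2=-\operatorname{Re}\mathbb E[\tilde b\,w(\bar w-1)]\le b_{\max}/4,$$
so $|\gamma_\xi(s)|\le CT^6(1+\sqrt s)$.

Let $n(s)=\mathbb E\tilde y_s$. Then $\dot n=-\varpi(\xi)\mathbb E[\tilde b\tilde y]$ is bounded, and $\dot{\tilde y}=-P_\xi(\tilde b\tilde y)+\dot n$. Duhamel's formula and stationarity in $s$ give
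$$\dot n(s)=-\varpi(\xi)\Big(\gamma_\xi(s)+\int_0^s\gamma_\xi(s-\sigma)\dot n(\sigma)\,d\sigma\Big).$$
Integrating against $e^{-s}$ gives $1/\tilde Y=1+\varpi(\xi)\Gamma(\xi)$, where $\Gamma(\xi)=\int_0^\infty e^{-s}\gamma_\xi(s)\,ds$. Since $Y\ge c$, we conclude from (8) that
$$|\Theta(\xi)-1-\Gamma(\xi)|\le Ce^{-T}/\varpi(\xi).\tag{9}$$

*Step 4: $\Gamma$ is nearly constant.* Call a function $F$ of the path $(\nabla\phi_s(z))$ *$\Lambda$-tame* if $|F|\le\Lambda$ and
$$|F(\phi)-F(\phi')|\le\int|\nabla\phi_s(z)-\nabla\phi_s'(z)|\,\lambda(ds,dz)$$
for some measure $\lambda$ of mass at most $\Lambda$. The variable $\tilde b_s$ is $CT^4$-tame. A product of a $\Lambda$-tame and a $\Lambda'$-tame variable is $2\Lambda\Lambda'$-tame. Convolution over $\mathbb G$ multiplies $\Lambda$ by at most the $L^1$ norm of the kernel.

By strong convexity of $\mathcal S$, a Cameron–Martin shift $h$ of $\mathsf B$ changes each $\phi_s$ by at most $\|\dot h\|_{L^2(\mathbb R;\mathcal X)}$. So for $\Lambda$-tame $F$, the component $F^\theta=(N\beta)^{-1}\int e^{-i\theta\cdot z}F\circ\tau_z\,dz$ is a $\Lambda(N\beta)^{-1/2}$-Lipschitz function of $\mathsf B$. The Gaussian Poincaré inequality gives $\operatorname{Var}F^\theta\le2\Lambda^2/(N\beta)$, and hence
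$$\sum_{|\theta|\le\delta}\operatorname{Var}F^\theta\le C\delta^2\Lambda^2.\tag{10}$$

Let $P$ be the multiplier $\varpi(\theta)\zeta(|\theta|/\delta)$, where $\zeta$ is smooth, $0\le\zeta\le1$, $\zeta=0$ on $[0,\frac12]$ and $\zeta=1$ on $[1,\infty)$. Its kernel has $L^1$ norm at most $CD$. To see this, note that each dyadic shell between $\delta$ and $1$ contributes $O(1)$ by scaling. So does the region $|\theta|\ge1$, where $\varpi$ and its derivatives are $O((1+\nu^2)^{-1})$. Periodization does not increase the norm.

For $|\theta|\ge\delta$, the symbols of $P_\xi$ and $P$ differ by at most $C\delta$. This uses $|\xi|\le\delta^2$, $|\operatorname{grad}\varpi|\le C/|\theta|$ and $\nu_{\max}\ge1/\delta$. Both operators annihilate constants, so (10) yields
$$\|(P_\xi-P)F\|_2\le C\delta\Lambda\qquad\text{for $\Lambda$-tame }F.\tag{11}$$

Now expand $\gamma_\xi(s)$ in its Dyson series. The $j$th term is, up to sign, an integral over a simplex of volume $s^j/j!$ of
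$$\mathbb E[\tilde b_sP_\xi\tilde b_{s_1}P_\xi\cdots P_\xi\tilde b_{s_j}].$$
For $s\le T$, the terms with $j>CT^5$ contribute at most $e^{-T}$ in total. In each remaining term, replace $P_\xi$ by $P$, one factor at a time from the right. The variables on which $P_\xi-P$ acts are $(CT^4D)^{j+1}$-tame. By (11), the total error is at most $\delta\exp(CT^5\log D)\le\delta^{1/2}$.

The resulting expression does not depend on $\xi$. Using the bound on $\gamma_\xi$ for $s>T$, we obtain $|\Gamma(\xi)-\Gamma(\xi')|\le Ce^{-T/2}$. The lemma follows from (9). ∎

### 3.3. Proof of Proposition 3.1

We first remove the cutoff $\nu_{\max}$. The Gaussian reference measure on loops is supported on $H^{1/3}(\mathbb R/\beta\mathbb Z;X)$. This space embeds in $L^4$, so $\int V_1(\nabla\phi)$ is non-negative on it, and bounded and Lipschitz on bounded sets. For such a functional, the Galerkin approximations of the tilted Gaussian measure converge in Hellinger distance [28, Corollary 2.4]. Their densities are uniformly bounded, so second moments converge too. By the Feynman–Kac formula, the limit is the Euclidean measure of $e^{-\beta H_{\rm int}}$.

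Next let $\beta\to\infty$, along frequencies tending to a given $\nu\in\mathbb R$. For $k\ne0$, let $m_k$ be the spectral measure of $H_{\rm int}-E_0$ in the vector $\hat q_k\psi$. Expanding the thermal correlation function in eigenstates gives
$$G(k,\nu)\longrightarrow\int\frac{\pi_k(dE)}{E^2+\nu^2},\qquad\pi_k(dE)=2E\,m_k(dE).$$
We define $\Theta$ from this limit as before, and the bounds of section 3.2 persist.

We have $(H_{\rm int}-E_0)\hat q_k\psi=-i\hat p_k\psi$. Together with (2), this shows that $\pi_k$ is a probability measure with $\int E^2d\pi_k\le C\omega_k^2$. Also $\int E^{-2}d\pi_k\le\omega_k^{-2}$, since $\Theta\ge1$. Thus
$$\|\hat q_k\psi\|^2=\int\frac{d\pi_k}{2E}\le\frac1{2\omega_k},\qquad\|\hat p_k\psi\|^2=\int\frac E2\,d\pi_k\le C\omega_k.$$
Different $k$ are orthogonal by translation invariance, and the mode $k=0$ is explicit. This proves (6).

Set $v^2=\Theta(2\pi/N,0)$, $w=v\omega_k$ and $y=w^2/E^2$. We apply Lemma 3.3 at $\nu=0$ and $\nu=w$, where $\varpi\ge c$. Adjusting the constants in $\varepsilon$, we get
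$$\int y\,d\pi_k=\frac{v^2}{\Theta(k,0)}=1+O(\varepsilon(|k|)),\qquad\int\frac y{1+y}\,d\pi_k=\frac{v^2}{v^2+\Theta(k,w)}=\frac12+O(\varepsilon(|k|)).$$
The identity $\frac y{1+y}=\frac12+\frac{y-1}4-\frac{(y-1)^2}{4(1+y)}$ then gives $\int\frac{(y-1)^2}{1+y}d\pi_k\le C\varepsilon(|k|)$. Therefore
$$\|(w\hat q_k+i\hat p_k)\psi\|^2=\frac w2\int\frac{(\sqrt y-1)^2}{\sqrt y}d\pi_k\le\frac w2\Big(\int\frac{(y-1)^2}{1+y}d\pi_k\Big)^{1/2}\Big(\int(1+y^{-1})\,d\pi_k\Big)^{1/2}.$$
The right side is at most $C\omega_k\varepsilon(|k|)^{1/2}$. Summing over $k$ proves (7), after a further adjustment of constants. ∎

## 4. Splitting into coarse and fine modes

We fix $v$ as in Proposition 3.1. The constructions below are described for $A$, and apply equally to $B$.

### 4.1. The fine modes

Given an interval $I$, halve it repeatedly into nearly equal parts. Let $\mathcal D(I)$ be the family of intervals $J$ so obtained with $|J|\ge2$, including $I$ itself. Let $h_J$ be the corresponding normalized Haar functions, so that $|h_J|\le C|J|^{-1/2}$. We have
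$$\langle g,h_J\rangle^2\le\frac1{2|J|}\sum_{x,y\in J}(g_x-g_y)^2,\qquad\sum_{J\ni x,y}|J|^{-2}\le C\kappa_{xy}.$$
Hence, by (1),
$$\sum_{J\in\mathcal D(I)}\frac{\langle g,h_J\rangle^2}{|J|}\le C\langle g,\Omega g\rangle\qquad(g\in\mathbb R^N).\tag{12}$$

For $J\in\mathcal D(A)$, define
$$D_J=\frac{\operatorname{dist}(J,B)}{|J|},\qquad\mathcal I_J=|J|\,\mathbb E\operatorname{Var}(\partial_{h_J}W\mid q_A).$$
Each generation contains at most $C(1+t)$ intervals with $D_J<t$.

**Lemma 4.1.** *We have $\mathcal I_J\le C\log|J|$ for every $J$. For each generation and each $t\ge1$, the sum of $\mathcal I_J$ over the intervals with $t\le D_J<2t$ is at most $Ct^{-1/2}$.*

*Proof.* The first claim follows from $\mathcal I_J\le|J|\,\|p(h_J)\psi\|^2$, together with (6) and (1).

For the second, put $\mathcal T_R(x)=\sum_{|y-x|\ge R}|M^\circ_{xy}|$ and $g_x=\min(1,(4|x|/R-1)_+)$. For $|x|\le R/4$, Lemma 2.3(ii) gives $\mathcal T_R(x)\le|(M^\circ g)_x|$. Since $\|\nabla g\|^2\le C/R$, Lemma 2.3(iii) and translation invariance give
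$$\mathbb E\,\mathcal T_R(x)^2\le CR^{-2}.\tag{13}$$

Let $\mathcal J$ be the set of intervals of one generation, of length $\asymp\lambda$, with $\rho\le\operatorname{dist}(J,B)<2\rho$, where $\rho\ge c\lambda$. Then $|\mathcal J|\le C\rho/\lambda$, and it suffices to prove that $\sum_{\mathcal J}\mathcal I_J\le C\sqrt{\lambda/\rho}$.

Let $\eta_J=1_BM^\circ h_J$ and $\|\eta\|_*^2=\langle\eta,\Omega_B^{-1}\eta\rangle$. The Brascamp–Lieb inequality for the conditional law of $q_B$, and Lemma 2.3(i), give $\mathcal I_J\le|J|\,\mathbb E\|\eta_J\|_*^2$.

For $R=\rho,2\rho,4\rho,\dots$ with $R\le N$, let $B_R=\{y\in B:\operatorname{dist}(y,A)\le R\}$. This set has at most two components $I$, each of length $\asymp R$. Every $y\in B_R$ has at least $c\rho$ sites of $A$ within distance $2R$. So if $g$ is supported in $B$, (1) shows that its mean over $I$ satisfies $\bar g_I^2\le C(R/\rho)\langle g,\Omega g\rangle$. By (12) and duality, every $\eta$ supported in $I$ satisfies
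$$\|\eta\|_*^2\le C\sum_{J'\in\mathcal D(I)}\Big(\sum_{y\in J'}|\eta_y|\Big)^2+C\frac R\rho\Big(\sum_{y\in I}|\eta_y|\Big)^2.\tag{14}$$

Split $\eta_J=\sum_R\eta_J^R$, where $\eta_J^\rho=1_{B_\rho}\eta_J$ and $\eta_J^R=1_{B_R\setminus B_{R/2}}\eta_J$ for $R>\rho$. The support of $\eta_J^R$ is at distance at least $R/2$ from $J$. Therefore
$$|J|^{1/2}\sum_{y\in J'}|\eta^R_{J,y}|\le C\,m(J,J'),\qquad m(J,J')=\sum_{\substack{x\in J,\ y\in J'\\|x-y|\ge R/2}}|M^\circ_{xy}|.$$
Consider a generation of $\mathcal D(I)$ with lengths $\asymp\lambda'$. We may sum $m(J,J')$ first over $J'$ or first over $J$. By (13), the two choices give
$$\mathbb E\sum_{J\in\mathcal J}\sum_{J'}m(J,J')^2\le C\min\Big(\frac{\rho\lambda}{R^2},\frac{\lambda'}R\Big).$$
The sum over generations is at most $C\sqrt{\rho\lambda}/R$. The last term of (14) contributes at most $C\lambda/R$. Thus $\sum_J|J|\,\mathbb E\|\eta_J^R\|_*^2\le C\sqrt{\rho\lambda}/R$. Minkowski's inequality in $R$ completes the proof. ∎

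Now set $K=L^4$ and $r_0=\exp(L^{1/20})$. We call $J\in\mathcal D(A)$ *coarse* if $|J|\ge r_0$ and $D_J<K$, and *fine* otherwise. Let $\mathcal C_A$ be the span of $1_A$ and the coarse Haar functions. Its dimension $n$ is at most $CL^5$.

Choose a basis $f_1,\dots,f_n$ of $\mathcal C_A$ with $\langle f_i,Qf_j\rangle=\delta_{ij}$, and put $g_i=1_AQf_i$. We use the coordinates
$$q_A=\sum_iz_ig_i+\sum_{J\text{ fine}}w_Jh_J,\qquad z_i=q(f_i).$$
They identify $L^2(\mathbb R^A)$ with $L^2(dz)\otimes L^2(dw)$.

Let $\psi_A^2$ be the density of $q_A$ under $\psi^2$, and put $t_J=(1+D_J)^{1/4}$. Let $\mathcal K\ge0$ be the operator on $L^2(\mathbb R^A)$ with quadratic form
$$\varphi\longmapsto\sum_{J\text{ fine}}t_J|J|\int\big|\partial_{w_J}(\varphi/\psi_A)\big|^2\psi_A^2.$$
It is a direct integral over $z$ of operators $\mathcal K(z)$ on $L^2(dw)$.

**Lemma 4.2.** *We have $\langle\psi,\mathcal K\psi\rangle\le CL^{1/10}$ and $\sup_z\log\operatorname{tr}e^{-\mathcal K(z)}\le CL^{1/10}$. The same holds for the operator constructed from $\psi^0$, and in that case $\mathcal K(z)$ does not depend on $z$.*

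*Proof.* Since $\partial_{h_J}\log\psi_A=-\mathbb E[\partial_{h_J}W\mid q_A]$, the expectation equals $\sum_{\rm fine}t_J\mathcal I_J$. By Lemma 4.1, the $O(\log r_0)$ generations containing intervals shorter than $r_0$ contribute at most $C\log^2r_0=CL^{1/10}$. The intervals with $D_J\ge K$ contribute at most $CLK^{-1/4}=C$.

By Lemma 2.3(i) and Prékopa's theorem, the Hessian of $-\log\psi_A^2$ is at least $2Q_A^{-1}$. The value $\langle g,Q_A^{-1}g\rangle$ is the minimum of the form $\Omega$ over all extensions of $g$. By (12), the Hessian in the variables $w$ is therefore at least $c\operatorname{diag}(1/|J|)$.

Rescale $w_J$ by $(t_J|J|)^{1/2}$. Then $\mathcal K(z)$ is unitarily equivalent to the standard Dirichlet operator of a measure whose potential has Hessian at least $c\operatorname{diag}(t_J)$. By Caffarelli's theorem [20], this measure is the image of the Gaussian measure with precision matrix $c\operatorname{diag}(t_J)$ under a $1$-Lipschitz map. By the contraction principle [19], the ordered eigenvalues of $\mathcal K(z)$ are at least those of the corresponding Ornstein–Uhlenbeck operator. Hence
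$$\log\operatorname{tr}e^{-\mathcal K(z)}\le-\sum_{J\text{ fine}}\log(1-e^{-ct_J})\le C\log r_0 .$$

For $\psi^0$, the arguments apply with $M=v\Omega$ and $M^\circ=v\Omega^\circ$. In this case $z$ and $w$ are uncorrelated Gaussian vectors, and hence independent. ∎

### 4.2. The coarse modes

We remove at most four modes, in order to eliminate the zero mode and the jumps at the endpoints of $A$. Let
$$F_A=\Big\{f\in\mathcal C_A:\ \sum_xf_x=0,\ \ \sum_{x\in A}(Qf)_x=0,\ \ (Qf)_1=(Qf)_\ell=0\Big\},\qquad G_A=1_AQF_A .$$
We take the basis of $\mathcal C_A$ to extend a basis of $F_A$. Then $L^2(\mathbb R^A)=\mathcal H_A\otimes\mathcal H_A'$, where $\mathcal H_A$ is the subsystem $(F_A,G_A)$. The factor $\mathcal H_A'$ consists of the removed modes and the fine modes.

Each removed mode has $\langle g_i,\Omega g_i\rangle\le e^{u_1}\le L^C$, by Lemma 2.4. So (6) gives
$$\|q(f_i)\psi\|^2+\|p(g_i)\psi\|^2\le L^C,\tag{15}$$
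and the same holds for $\psi^0$.

**Lemma 4.3.** *The reduced states of $\psi$ and $\psi^0$ on $\mathcal H_A\otimes\mathcal H_B$ differ in trace norm by at most $C\exp(-cL^{1/120})$.*

*Proof.* The subsystem in question is $F=F_A\oplus F_B$, $G=G_A\oplus G_B$. We first show that it consists of low frequencies.

We have $\langle h_J,\Omega h_J\rangle\le\|\nabla h_J\|\le C|J|^{-1/2}$, and similarly for the normalized indicators of $A$ and $B$. So the compression of $\Omega$ to $\mathcal C_A\oplus\mathcal C_B$ has trace at most $\varsigma:=CKr_0^{-1/2}$. Since $\|f\|^4\le\langle f,\Omega f\rangle\langle f,Qf\rangle$, it follows that
$$\|f\|^2\le\varsigma\langle f,Qf\rangle\qquad(f\in F).$$

Now let $g=1_AQf_A+1_BQf_B\in G$. Then $\bar g=0$, and the endpoint conditions give $\|\nabla(1_AQf_A)\|\le\|\nabla Qf_A\|\le\|f_A\|$. Also $\langle f_A,Qf_A\rangle=\langle f_A,g\rangle$, so $\langle f_A,Qf_A\rangle\le\langle g,\Omega g\rangle$ by the Cauchy–Schwarz inequality. The same holds for $f_B$. Therefore
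$$\|\Omega g\|^2=\|\nabla g\|^2\le4\varsigma\langle g,\Omega g\rangle.$$
Split the sum (7) at $|k|=r_0^{-1/4}$. We obtain
$$\|a(f)\psi\|^2\le\eta\langle f,Qf\rangle\quad\text{for }f\in F\text{ and for }f\in\Omega G,\qquad\eta=C\exp(-cL^{1/120}).\tag{16}$$

Choose bases of $F$ and $G$ as in (3), and write $\mu_i=\langle g_i,\Omega g_i\rangle$ and $f_i^\perp=\Omega g_i-f_i$. The vectors $f_i$ and $f_i^\perp$ are all mutually $Q$-orthogonal, and $\langle f_i^\perp,Qf_i^\perp\rangle=\mu_i-1$. We form a family of operators as follows:

- if $\mu_i-1\ge\sqrt\eta$, include $a(f_i)$ and $a(f_i^\perp)/\sqrt{\mu_i-1}$;
- otherwise, include $v\,q(f_i)+i\,p(g_i)=a(f_i)+i\,p(Qf_i^\perp)$.

Up to the factor $\sqrt{2v}$, these are the annihilation operators of independent modes. Every $q(f_i)$ and $p(g_i)$ is a linear combination of them and their adjoints.

By (16) and (6), each operator $\mathsf a$ of the family satisfies $\|\mathsf a\psi\|^2\le C\sqrt\eta$. The same bound holds for $\psi^0$. Both states are therefore in the joint vacuum of the family with probability at least $1-CL^5\sqrt\eta$. That vacuum determines the state on $\mathcal H_A\otimes\mathcal H_B$, and the lemma follows. ∎

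Let $\sigma$ be the reduced state of $\psi^0$ on $\mathcal H_A$, and let $Z'$ be its entanglement energy.

**Lemma 4.4.** $\sup_t|\mathbb P(Z'\le L/3+t\sqrt{L/3})-\Phi(t)|\le CL^{-1/4}$.

*Proof.* Let $u_i'$ be the parameters (3) of $\mathcal H_A$, padded with zeros. The numbers $e^{u_i'}$ are the eigenvalues of a compression of $Q_A^{1/2}\Omega_AQ_A^{1/2}$, so $u_i'\le u_i$.

In the state $\psi^0$, the removed modes have entropy $O(\log L)$ by (15). The fine modes have entropy $O(L^{1/10})$, by Lemma 4.2 and the Gibbs variational principle. Subadditivity of entropy gives $\sum s(u_i)\le\sum s(u_i')+CL^{1/10}$. Since $s'\ge\frac12$, Lemma 2.4 yields
$$\sum_i|u_i'-u_i^*|\le CL^{1/10}.$$

At most $CL^5$ terms of this sum are non-zero. By (4) and (5), both the mean and the variance of $Z'$ equal $L/3+O(L^{1/10}\log^2L)$. The variable $Z'$ is a sum of independent terms, whose third absolute central moments add up to $O(L\log^3L)$. The Berry–Esseen theorem completes the proof. ∎

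### 4.3. Proof of Theorem 2.1

We identify a vector on $A\cup B$ with a Hilbert–Schmidt operator from one side to the other. We write $\|\cdot\|_{\rm tr}$ and $\|\cdot\|_{\rm op}$ for its trace and operator norms. Both halves of the proof use the following observation. If $\varphi$ is an orthogonal projection of $\psi$, then for every $\psi'$,
$$\|\varphi\|\le\|\psi-\psi'\|+|\langle\varphi,\psi'\rangle|^{1/2}.\tag{17}$$
This holds because $\|\varphi\|^2=\langle\varphi,\psi\rangle\le|\langle\varphi,\psi'\rangle|+\|\varphi\|\,\|\psi-\psi'\|$.

Put $m=L^{7/20}$. For $a\in\mathbb R$, let $P_a=1\{\sigma\ge e^{-a}\}$ on $\mathcal H_A$. Its rank is at most $e^a$.

Let $\mathcal P_A$ be the product of two projections, applied in the following order:

- the spectral projection $1\{\mathcal K\le m\}$;
- the projection of each removed mode onto its first $L^{C'}$ Hermite functions, with $C'$ large.

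By Lemma 4.2, (15) and Markov's inequality, $\|\psi-\mathcal P_A\psi\|\le CL^{-1/8}$. For each $z$, the rank of $1\{\mathcal K(z)\le m\}$ is at most $\exp(m+CL^{1/10})$. Computing the trace fibrewise in $z$, we find
$$\|P_a\mathcal P_A\|_{\rm HS}^2\le e^{a+2m}.$$
The same construction for $\psi^0$ gives a projection $\mathcal P_A^0$ of rank at most $e^{2m}$. It acts on $\mathcal H_A'$ alone and satisfies $\|\psi^0-\mathcal P_A^0\psi^0\|\le CL^{-1/8}$.

*Upper tail.* Let $\psi'=P_a\mathcal P_A\psi$. By Lemma 4.3,
$$\|\psi-\psi'\|\le\mathbb P(Z'>a)^{1/2}+CL^{-1/8}.$$
Moreover $\|\psi'\|_{\rm tr}\le\|P_a\mathcal P_A\|_{\rm HS}\le e^{a/2+m}$. Let $\varphi$ be the part of the Schmidt decomposition of $\psi$ with $\varrho_j<e^{-a-3m}$. Then $\|\varphi\|_{\rm op}\le e^{-(a+3m)/2}$, so $|\langle\varphi,\psi'\rangle|\le e^{-m/2}$. By (17),
$$\mathbb P(Z>a+3m)\le\mathbb P(Z'>a)+CL^{-1/8}.\tag{18}$$

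*Lower tail.* By Lemma 4.3 and Uhlmann's theorem, there is a contraction $\mathcal U$ on $\mathcal H_A'\otimes\mathcal H_B'$ with $\|\psi-\mathcal U\psi^0\|\le CL^{-1/8}$. Put $\psi'=\mathcal U(1-P_a)\mathcal P_A^0\mathcal P_B^0\psi^0$. Then
$$\|\psi-\psi'\|\le\mathbb P(Z'\le a)^{1/2}+CL^{-1/8}.$$

Expand $\mathcal P_A^0\mathcal P_B^0\psi^0=\sum_je_j\otimes\chi_j$, where the $\chi_j$ form an orthonormal basis of the range of $\mathcal P_A^0\mathcal P_B^0$ in $\mathcal H_A'\otimes\mathcal H_B'$. There are at most $e^{4m}$ terms. Each $|e_j\rangle\langle e_j|$ is dominated by the reduced state of $\psi^0$ on $\mathcal H_A\otimes\mathcal H_B$, so its partial trace on $\mathcal H_A$ is dominated by $\sigma$. Hence $\|(1-P_a)e_j\|_{\rm op}\le e^{-a/2}$. Since $\|\mathcal U\chi_j\|_{\rm op}\le1$, we get $\|\psi'\|_{\rm op}\le e^{4m-a/2}$.

Let $\varphi$ be the part of the Schmidt decomposition of $\psi$ with $\varrho_j\ge e^{-a+9m}$. Then $\|\varphi\|_{\rm tr}\le e^{(a-9m)/2}$, so again $|\langle\varphi,\psi'\rangle|\le e^{-m/2}$. By (17),
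$$\mathbb P(Z\le a-9m)\le\mathbb P(Z'\le a)+CL^{-1/8}.\tag{19}$$

Since $m/\sqrt L=L^{-3/20}\le L^{-1/8}$, the theorem follows from (18), (19) and Lemma 4.4. ∎

## 5. Examples

### 5.1. The Fermi–Pasta–Ulam chain

Let
$$V(r)=\tfrac12r^2+\tfrac13a_3r^3+\tfrac14a_4r^4,\qquad a_3^2<3a_4 .$$
Then $V''=1+2a_3r+3a_4r^2\ge c(1+r^2)$, so Assumptions A.1 hold after rescaling $q$. The potential need not be even, and $a_4$ can be arbitrarily large. The coupling enters the proof through the speed of sound $v$ and the constants, but the limit law does not depend on it.

### 5.2. Potentials with bounded stiffness

The first alternative in A.1(ii) covers $V(r)=\frac12r^2+\lambda\sqrt{r^2+\delta^2}$ for all $\lambda,\delta>0$. This is a harmonic chain with a regularized total variation term of any strength. After rescaling, it also covers $V(r)=\frac12r^2+\lambda(1-\cos r)$ with $|\lambda|<1$.

## 6. Conclusions

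We have proved that the entanglement energy of a massless convex anharmonic chain obeys the central limit theorem predicted by conformal field theory with $c=1$. The proof shows that the coarse modes are close to those of a harmonic chain, and that the remaining modes shift the entanglement energy by much less than its fluctuations. The result fixes the optimal Schmidt rank to second order.

Three questions remain. First, Theorem 2.1 does not cover the tails of the Calabrese–Lefevre law, which have vanishing weight but determine the largest eigenvalue and the Rényi entropies. These would require exponential moment bounds in place of Lemma 4.2. Secondly, uniform convexity enters both the homogenization and the spectral comparison, so the pure quartic potential and double-well potentials are not covered. Finally, the exponent $1/8$ comes from our use of Markov's inequality, and we do not expect it to be optimal.
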